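\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\RR}{\mathcal R}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\newtheorem{Theorem}{Theorem}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}
\numberwithin{Theorem}{section}

\begin{document}
\title{The escape of light from a point source among flat mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Prompted by the trapping and illumination problems for polygonal billiards, we study the rays leaving a prescribed point of a compact flat surface with arbitrary cone angles. We prove that from every point almost every ray is dense, and that the directions which miss a given segment up to time $L$ have measure $O(1/\log L)$. This proves the conjecture of O'Rourke and Petrovici that finitely many disjoint segment mirrors cannot trap the light of a point source. In fact almost every ray escapes. It also shows that in every polygon, rational or not, every point illuminates an open dense set whose complement is totally disconnected.
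\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Light rays among segment mirrors}
Let $\M\subset\R^2$ be a finite union of closed line segments, each of which is a mirror on both sides. Light leaves a point $x\notin\M$ in every direction, moves at unit speed, and reflects with equal angles. A ray stops if it reaches an endpoint of a segment or a point where two segments cross. It \emph{escapes} if it is eventually a half-line.

The question behind this paper is due to O'Rourke and Petrovici~\cite{OP}: \emph{can pairwise disjoint mirrors trap all the light from a point source?} They conjectured in 2001 that the answer is no; this is Problem~31 of~\cite{TOPP}. Individual rays can be trapped, even aperiodically~\cite{MSZ}. Milovich~\cite{Milovich} proved the conjecture when all angles between the mirrors lie in $\pi\Q$.

With no assumption on the angles, we show for disjoint mirrors and every source that
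\begin{equation}\label{eq:escape}
|\{\beta:\text{ the ray in direction $\beta$ does not escape}\}|=0,
\end{equation}
and for every polygonal billiard table $P$ and every source in $P$ that
\begin{equation}\label{eq:dense}
|\{\beta:\text{ the trajectory in direction $\beta$ is not dense in $P$}\}|=0.
\end{equation}
Here $|\cdot|$ is angular measure.

\subsection{Organization of the paper}
The remainder of \S\ref{sec:intro} introduces flat surfaces and gives precise forms of (\ref{eq:escape}) and (\ref{eq:dense}). In \S\ref{sec:renorm} we set up the renormalization of holonomy vectors. In \S\ref{sec:results} we state three energy estimates and deduce the main theorem from them. The first estimate is proved in \S\ref{sec:circle} and the other two in \S\ref{sec:bounds}. Mirrors and polygons are treated in \S\ref{sec:billiards}.

\subsection{Flat surfaces}
A \emph{flat surface} is a connected oriented surface $S$ without boundary, together with a complete metric and a finite set $\Sigma$ of \emph{singular points}. We require that $S\setminus\Sigma$ be locally isometric to the plane, and that near each $v\in\Sigma$ the metric be that of a Euclidean cone of some angle $\alpha_v>0$. There is no condition on the angles or on the holonomy. For $v\notin\Sigma$ we put $\alpha_v=2\pi$.

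The open ball $D(v,r)$ is \emph{standard} if it contains no singular point other than possibly $v$, and polar coordinates at $v$ identify it with the ball of radius $r$ about the tip of the cone of angle $\alpha_v$.

\subsection{Rays}
The directions at a point $x\in S$ form a circle of length $\alpha_x$. The \emph{ray} $\gamma_\beta$ is the unit speed geodesic leaving $x$ in the direction $\beta$, stopped if it arrives at $\Sigma$. For a closed set $U$, let $\tau_U(x,\beta)\in[0,\infty]$ be the first time this ray meets $U$.

\subsubsection{Holonomy vectors}
For $p\in S\setminus\Sigma$, let
\begin{equation}\label{eq:Lambda}
\La_p:=\{l\beta:\text{ the ray from $p$ in direction $\beta$ stops at time $l$}\}\subset T_pS.
\end{equation}
These are the holonomy vectors of the straight segments that join $p$ to a singular point.

\subsection{Decay of trapped directions}
Our main theorem holds at every point of every compact flat surface.

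\begin{Theorem}\label{theorem:main}
Let $S$ be a compact flat surface and let $x\in S$. Then almost every ray from $x$ is dense in $S$.

More precisely, there is a constant $C$, depending only on $S$, with the following property. Let $y\notin\Sigma\cup\{x\}$ and $0<\delta\le 1/2$ be such that the balls of radius $6\delta$ about the points of $\Sigma\cup\{x,y\}$ are standard and pairwise disjoint. Let $U$ be a closed straight segment of length $4\delta$ with midpoint $y$. Then for all $L>1$,
\begin{equation}\label{eq:main}
|\{\beta:\tau_U(x,\beta)>L\}|\le C\,\frac{\log(1/\delta)}{\log L}.
\end{equation}
\end{Theorem}

The complement of finitely many disjoint closed segments is connected. The next result therefore contains the conjecture of O'Rourke and Petrovici.

\begin{Theorem}\label{theorem:mirrors}
Let $\M$ be any finite union of segment mirrors, and let $x$ be any point of the unbounded component of $\R^2\setminus\M$. Then almost every ray from $x$ escapes. If $D$ is an open disc containing $\M\cup\{x\}$, the directions whose rays have not left $D$ by time $L$ have measure $O(1/\log L)$.
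\end{Theorem}

A \emph{polygon} will mean a bounded connected open set $P\subset\R^2$ whose boundary is a finite union of segments. Holes and slits are allowed. A point of $P$ is \emph{lit} by $x$ if it lies on a billiard trajectory from $x$, and is \emph{dark} otherwise. The illumination problem~\cite{Klee} asks how large the dark set can be.

\begin{Theorem}\label{theorem:illum}
Let $P$ be any polygon and let $x\in P$.
\begin{enumerate}
\item Almost every trajectory from $x$ is dense in $P$.
\item The lit set is open and dense, and the dark set is totally disconnected.
\item There is $\kappa=\kappa(P)$ such that, for all sufficiently small $\epsilon$, the points lit by time $\epsilon^{-\kappa}$ are $\epsilon$-dense in $P$.
\end{enumerate}
\end{Theorem}

For rational polygons much more is known. All but countably many directions are minimal~\cite{ZK}, and Leli\`evre--Monteil--Weiss~\cite{LMW} showed that the dark set is finite. Both results use the unfolding of $P$ to a compact translation surface, which an irrational polygon does not have (see the survey~\cite{Gutkin}).

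Among irrational polygons, the billiard flow is ergodic for a residual set~\cite{KMS}, and ergodicity of all irrational triangles is the subject of a recent preprint~\cite{OpenAI}. Ergodicity gives (\ref{eq:dense}) for almost every source, but the rays from a prescribed source form a null set in phase space. To our knowledge it was not known whether the dark set of a general polygon can have interior points, or whether even one ray must escape from a general family of disjoint mirrors. We use none of these results.

Our approach comes from Athreya--Chaika~\cite{AC}, who built on Marklof--Str\"ombergsson~\cite{MS}. A thin region around the direction $\theta$ is carried to a fixed region by a rotation followed by a diagonal matrix. A question about holonomy vectors near a random direction thus becomes an average over a circle of renormalized surfaces. In~\cite{AC} this average is evaluated using equidistribution in a stratum and the Siegel--Veech formula.

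We apply the same renormalization to the sets $\La_p$. There is no stratum here, and equidistribution is replaced by an inequality, with constant exactly $1$, for circle averages of Dirichlet energy. We glue a plane to $S$ along $U$ and apply this inequality to the capacity of small balls around the singular points, the source included. Before renormalization, the capacity is proportional to the total cone angle. After it, only the rays which reach the plane contribute. Hence almost all rays reach the plane.

\subsection{Curved mirrors and dark points}
Flatness is essential: a room with elliptical walls can have an open dark region~\cite{Penrose}. Polygons can have dark points, as Tokarsky showed~\cite{Tokarsky}. We do not prove that the dark set of an irrational polygon is finite, or that it has zero area. Nor do we decide whether every polygon is completely lit from some point.

\section{Renormalization on flat surfaces}\label{sec:renorm}

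In \S\ref{subsec:coord}--\S\ref{subsec:sv}, $S$ is a flat surface with $\Sigma\ne\emptyset$. It need not be compact.

\subsection{Coordinates and measure}\label{subsec:coord}
The surface $S\setminus\Sigma$ has isometric charts $z=x_1+ix_2$ with transition maps $z\mapsto e^{i\phi}z+c$. Let $M$ be its unit tangent bundle. In a chart, a point of $M$ is a pair $(p,\theta)$, and $T_pS$ is identified with $\R^2$. The measure and vector fields
\[
d\mu=dp\,\frac{d\theta}{2\pi},\qquad X=\cos\theta\,\partial_1+\sin\theta\,\partial_2,\qquad Y=-\sin\theta\,\partial_1+\cos\theta\,\partial_2
\]
do not depend on the chart. Here $dp$ is area. For $t\ge0$ we write $T=e^{t/2}$ and
\[
g_t=\begin{pmatrix}T^{-1}&0\\0&T\end{pmatrix},\qquad
r_\theta=\begin{pmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{pmatrix}.
\]

\subsection{Short holonomy vectors}
These matrices do not act on $S$ in general. However, the set $g_tr_{-\theta}\La_p\subset\R^2$ depends only on the point $(p,\theta)\in M$. Define
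\begin{equation}\label{eq:ell}
\ell_t(p,\theta):=\inf\{|g_tr_{-\theta}\xi|:\xi\in\La_p\}.
\end{equation}

\begin{lemma}\label{lemma:ell}
The infimum in \eqref{eq:ell} is attained, and $\ell_t$ is locally Lipschitz on $M$. Moreover,
\begin{gather}
T^{-1}\dist(p,\Sigma)\le\ell_t(p,\theta)\le T\dist(p,\Sigma),\label{eq:ell:size}\\
T^2(X\ell_t)^2+T^{-2}(Y\ell_t)^2\le1\quad\text{almost everywhere.}\label{eq:ell:grad}
\end{gather}
\end{lemma}

\begin{proof}
Write $|\xi|_\theta=|g_tr_{-\theta}\xi|$, so that $T^{-1}|\xi|\le|\xi|_\theta\le T|\xi|$. A shortest path from $p$ to $\Sigma$ is a straight segment, and (\ref{eq:ell:size}) follows.

Let $O_p$ be the set of $\xi\in T_pS$ for which the segment $\exp_p(s\xi)$, $0\le s\le1$, avoids $\Sigma$. This set is open, and $\exp_p:O_p\to S\setminus\Sigma$ is a local isometry. By completeness, $O_p$ contains the open ellipse $E=\{|\xi|_\theta<\ell_t(p,\theta)\}$. If it contained $\overline E$, it would contain a larger concentric ellipse, which is impossible since $O_p\cap\La_p=\emptyset$. Any point of $\overline E\setminus O_p$ lies in $\La_p$ and attains the infimum.

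Let $p,q$ lie in a convex chart and put $\zeta=q-p$. If $\zeta\in E$, then $E$ contains the open ellipse with center $\zeta$ and radius $\ell_t(p,\theta)-|\zeta|_\theta$. The map $\exp_p$ takes the radii of this ellipse to segments from $q$ which avoid $\Sigma$. Thus $\ell_t(q,\theta)\ge\ell_t(p,\theta)-|\zeta|_\theta$. The same inequality is trivial if $\zeta\notin E$. Exchanging $p$ and $q$ gives
\[
|\ell_t(p,\theta)-\ell_t(q,\theta)|\le|g_tr_{-\theta}(q-p)|.
\]
Also $|\xi|_{\theta'}\le(1+T^2|\theta-\theta'|)\,|\xi|_\theta$. So $\ell_t$ is locally Lipschitz in all variables, and the displayed inequality gives (\ref{eq:ell:grad}) wherever $\ell_t$ is differentiable.
\end{proof}

\subsection{A Siegel--Veech formula}\label{subsec:sv}
Let $\RR$ be the disjoint union of the circles of directions at the points of $\Sigma$. For a Borel function $\varphi:[0,\infty)\to[0,\infty)$, define its circle average
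\[
\varphi_t(l):=\frac1{2\pi}\int_0^{2\pi}\varphi\big(|g_tr_\theta(l,0)|\big)\,d\theta.
\]
Since $\det g_t=1$, polar coordinates give
\begin{equation}\label{eq:mass}
\int_0^\infty\varphi_t(l)\,l\,dl=\frac1{2\pi}\int_{\R^2}\varphi(|g_t\xi|)\,d\xi=\int_0^\infty\varphi(\rho)\,\rho\,d\rho.
\end{equation}
The following elementary counterpart of the formula of Veech~\cite{Veech} averages over the base point instead of over a stratum. Averages of this kind appear in Gutkin--Rams~\cite{GR}.

\begin{lemma}\label{lemma:sv}
For every Borel set $W\subset S\setminus\Sigma$,
\[
\int_{p\in W}\varphi(\ell_t)\,d\mu
\le\int_{p\in W}\sum_{\xi\in\La_p}\varphi(|g_tr_{-\theta}\xi|)\,d\mu
=\int_{\RR}\int_{\{l:\,\gamma_\beta(l)\in W\}}\varphi_t(l)\,l\,dl\,d\beta.
\]
\end{lemma}

\begin{proof}
The inequality holds because the infimum in (\ref{eq:ell}) is attained. After integration in $\theta$, the middle term is $\int_W\sum_{\xi\in\La_p}\varphi_t(|\xi|)\,dp$. Consider the map $(l,\beta)\mapsto\gamma_\beta(l)$ on the open subset of $(0,\infty)\times\RR$ where the ray has not yet stopped. It is a local isometry for the metric $dl^2+l^2d\beta^2$. Reversing segments identifies its fiber over $p$ with $\La_p$, with $l=|\xi|$. The equality is now the change of variables formula.
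\end{proof}

\subsection{Billiards and flat surfaces}\label{subsec:double}
The completion of a polygon $P$ in its path metric is a compact connected surface with polygonal boundary. Each slit contributes two sides. Gluing two copies with opposite orientations along their boundaries gives a compact flat surface $S_P$, whose singular points are the corners. The folding map $S_P\to\overline P$ is onto and $1$-Lipschitz, and it takes rays to billiard trajectories.

\section{Escaping rays}\label{sec:results}

Here we state our three estimates (\S\ref{subsec:energy} and \S\ref{subsec:ellipses}) and combine them to prove Theorem~\ref{theorem:main} (\S\ref{subsec:proof}).

\subsection{Circle averages of Dirichlet energy}\label{subsec:energy}
Call a real function $u$ on $M$ \emph{admissible} if it is locally Lipschitz, equals $1$ over a neighborhood of $\Sigma$, and vanishes over the complement of a compact subset of the surface. Put
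\[
u_0(p):=\frac1{2\pi}\int_0^{2\pi}u(p,\theta)\,d\theta,\qquad
\E_t(u):=\int_M\big(T^2(Xu)^2+T^{-2}(Yu)^2\big)\,d\mu.
\]
On a translation surface $\omega$, the quantity $\E_t(u)$ is the average over $\theta$ of the Dirichlet energy of $u(\cdot,\theta)$ on $g_tr_{-\theta}\omega$.

\begin{Theorem}\label{theorem:circle}
On any flat surface, for every admissible $u$ and every $t\ge0$,
\[
\int|\nabla u_0|^2\,dp\le\E_t(u).
\]
\end{Theorem}

\subsection{Attaching a plane}\label{subsec:plane}
Fix $S,x,y,\delta,U$ as in Theorem~\ref{theorem:main}. From now on, $C$ denotes positive constants which depend only on $S$.

Identify $D(y,6\delta)$ with a disc in a separate copy of $\R^2$, preserving orientation, and let $U'$ be the image of $U$. Cut $S$ along $U$ and $\R^2$ along $U'$. Glue the left bank of each cut to the right bank of the other. The endpoints of the cuts become two cone points $y_+,y_-$ of angle $4\pi$. We obtain a noncompact flat surface $\widehat S$, for which we take the singular set
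\[
\widehat\Sigma:=\Sigma\cup\{x,y_+,y_-\}.
\]
Up to a null set, $\widehat S$ is the union of $S\setminus U$ and the \emph{planar sheet} $\Pi:=\R^2\setminus U'$.

In the rest of this section and in \S\ref{sec:bounds}, the notation of \S\ref{sec:renorm} refers to $(\widehat S,\widehat\Sigma)$. In particular $\RR$ has total measure
\[
A:=\sum_{v\in\widehat\Sigma}\alpha_v\le C.
\]
A ray from $\widehat\Sigma$ which enters $\Pi$ does so from a point of $U'$. It then follows a half-line in $\Pi$ forever. Let
\[
\RR_L:=\{\beta\in\RR:\gamma_\beta(l)\in\Pi\text{ for some }l\le L\}.
\]

\subsection{Thinning ellipses}\label{subsec:ellipses}
Let $L\ge\delta^{-2}$. Choose $t$ so that $T^2\delta=L$, and put
\begin{equation}\label{eq:h}
h:=\log(T\delta)=\tfrac12\log(L\delta)\ge\tfrac14\log L>0.
\end{equation}
We have $\ell_t(p,\theta)\le\rho$ exactly when $\La_p$ meets the ellipse with semiaxis $\rho T$ in the direction $\theta$ and semiaxis $\rho/T$ across it. These ellipses play the role of the thinning wedges of~\cite{AC}. We weight all sizes $1\le\rho\le T\delta$ equally on a logarithmic scale, by setting
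\begin{equation}\label{eq:u}
u:=\psi\circ\ell_t,\qquad
\psi(\rho):=\begin{cases}1,&0\le\rho\le1,\\ 1-h^{-1}\log\rho,&1\le\rho\le T\delta,\\ 0,&\rho\ge T\delta.\end{cases}
\end{equation}
By (\ref{eq:ell:size}), $u=1$ where $\dist(p,\widehat\Sigma)\le1/T$, and $u=0$ where $\dist(p,\widehat\Sigma)\ge L$. So $u$ is admissible.

\begin{Prop}\label{prop:upper}
We have $\displaystyle \E_t(u)\le\frac{|\RR_L|}{h}+\frac{\area(S)}{h^2}$.
\end{Prop}

\begin{Prop}\label{prop:lower}
We have $\displaystyle \int_{\widehat S}|\nabla u_0|^2\,dp\ge\frac{A}{h}-\frac{C\log(1/\delta)}{h^2}$.
\end{Prop}

\subsection{Proof of Theorem~\ref{theorem:main}}\label{subsec:proof}
If $1<L<\delta^{-2}$, the right side of (\ref{eq:main}) exceeds $C/2$, and (\ref{eq:main}) holds as soon as $C\ge2\alpha_x$. So let $L\ge\delta^{-2}$. Theorem~\ref{theorem:circle}, applied on $\widehat S$, and the two propositions give
\[
\frac Ah-\frac{C\log(1/\delta)}{h^2}\le\frac{|\RR_L|}{h}+\frac{\area(S)}{h^2}.
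\]
Multiply by $h$, and use (\ref{eq:h}) and $\delta\le1/2$. We get
\[
|\RR\setminus\RR_L|=A-|\RR_L|\le C\,\frac{\log(1/\delta)}{\log L}.
\]
If a ray from $x$ in $\widehat S$ enters $\Pi$ by time $L$, then the ray in $S$ with the same direction has met $U$ by time $L$. This proves (\ref{eq:main}).

Every nonempty open subset of $S$ contains a segment $U$ to which (\ref{eq:main}) applies. Letting $L\to\infty$, we see that almost every ray from $x$ enters that set. Applying this to a countable base of the topology shows that almost every ray from $x$ is dense.\qed

\section{Circle averages}\label{sec:circle}

We now prove Theorem~\ref{theorem:circle} by expanding in Fourier series in $\theta$. The identity in \S\ref{subsec:modes} and its use along a chain of Fourier modes are the flat case of a method of Guillemin--Kazhdan~\cite{GK}. Related identities were used by Forni~\cite{Forni} on translation surfaces and by Forni--Moll~\cite{FM} on general flat surfaces. The resulting inequality is a form of velocity averaging~\cite{GLPS}. We give the full proof because \S\ref{subsec:proof} depends on the exact constant.

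\subsection{Fourier modes}\label{subsec:modes}
In a chart, let
\[
u_n(p)=\frac1{2\pi}\int_0^{2\pi}u(p,\theta)e^{-in\theta}\,d\theta,\qquad
\partial=\tfrac12(\partial_1-i\partial_2),\qquad \bar\partial=\tfrac12(\partial_1+i\partial_2).
\]
A change of chart multiplies each of $u_n$, $\partial u_n$ and $\bar\partial u_n$ by a constant of modulus one. So $u_n$ is a section of a flat unitary line bundle, and $|\partial u_n|$ and $|\bar\partial u_n|$ are globally defined.

\begin{lemma}\label{lemma:modes}
For every $n\in\Z$, we have $\int|\partial u_n|^2\,dp=\int|\bar\partial u_n|^2\,dp$.
\end{lemma}

\begin{proof}
Since $u_0$ is real, $|\partial u_0|^2=|\bar\partial u_0|^2=\frac14|\nabla u_0|^2$ pointwise. For $n\ne0$, admissibility shows that $u_n$ is Lipschitz, with compact support disjoint from $\Sigma$. For a smooth section $f$ with such a support, the $1$-form $\bar f\,df$ is globally defined, and
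\[
d(\bar f\,df)=\big(|\partial f|^2-|\bar\partial f|^2\big)\,d\bar z\wedge dz.
\]
Stokes' theorem gives the identity for $f$. By a partition of unity and mollification, $u_n$ is a limit of such sections in $H^1$.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:circle}}
Let $a_n$ be the common value in Lemma~\ref{lemma:modes}. By Parseval's identity $\sum_n a_n=\int|\partial u|^2\,d\mu<\infty$, so $a_n\to0$. We have
\[
X=e^{i\theta}\partial+e^{-i\theta}\bar\partial,\qquad Y=i\big(e^{i\theta}\partial-e^{-i\theta}\bar\partial\big).
\]
The $n$th Fourier coefficients of $Xu$ and $Yu$ are therefore
\[
X_n=\partial u_{n-1}+\bar\partial u_{n+1},\qquad Y_n=i\big(\partial u_{n-1}-\bar\partial u_{n+1}\big).
\]
Complex numbers satisfy $|a|^2-|b|^2\le|a+b|\,|a-b|$. Hence
\[
a_{n-1}-a_{n+1}\le\int|X_n||Y_n|\,dp\le\frac12\int\big(T^2|X_n|^2+T^{-2}|Y_n|^2\big)\,dp.
\]
Sum over $n=1,3,5,\dots$. The left side telescopes to $a_0$. Since $Xu$ and $Yu$ are real, $|X_{-n}|=|X_n|$ and $|Y_{-n}|=|Y_n|$, so the positive modes carry at most half of each squared norm. Thus $a_0\le\frac14\E_t(u)$. As $a_0=\frac14\int|\nabla u_0|^2\,dp$, the theorem follows.\qed

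\section{Energy bounds}\label{sec:bounds}

This section proves Propositions~\ref{prop:upper} and~\ref{prop:lower}. We work on $\widehat S$, with the function $u$ of (\ref{eq:u}).

\subsection{Proof of Proposition~\ref{prop:upper}}
Let $\varphi(\rho)=(h\rho)^{-2}$ for $1\le\rho\le T\delta$, and $\varphi(\rho)=0$ otherwise. By (\ref{eq:ell:grad}) and the chain rule,
\[
\E_t(u)\le\int_M\varphi(\ell_t)\,d\mu.
\]
Since $\varphi\le h^{-2}$, the points $p\in S\setminus U$ contribute at most $\area(S)/h^2$.

For the points $p\in\Pi$ we use Lemma~\ref{lemma:sv} with $W=\Pi$. If $l>L$, then $|g_tr_\theta(l,0)|\ge l/T>T\delta$, so $\varphi_t(l)=0$. The inner integral in that lemma therefore vanishes unless $\beta\in\RR_L$. For $\beta\in\RR_L$, by (\ref{eq:mass}), it is at most
\[
\int_0^\infty\varphi(\rho)\,\rho\,d\rho=\frac1{h^2}\int_1^{T\delta}\frac{d\rho}\rho=\frac1h.
\]
So $\Pi$ contributes at most $|\RR_L|/h$.\qed

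\subsection{The mean on a disc in the plane}
Let $B\subset\Pi$ be a disc of radius $\delta$ whose center lies on the perpendicular bisector of $U'$, at distance $3\delta$ from $U'$. Let $m_B$ be the mean of $u_0$ over $B$.

\begin{lemma}\label{lemma:B}
We have $m_B\le A/h$.
\end{lemma}

\begin{proof}
Integration by parts gives $\int_0^\infty\psi=(T\delta-1)/h$. The function $\psi$ is nonincreasing, $|g_tr_\theta(l,0)|\ge Tl|\sin\theta|$, and $\sin\theta\ge2\theta/\pi$ on $[0,\pi/2]$. Hence
\[
\psi_t(l)\le\frac2\pi\int_0^{\pi/2}\psi(2Tl\theta/\pi)\,d\theta\le\frac1{Tl}\int_0^\infty\psi\le\frac{\delta}{hl}.
\]
A ray from $\widehat\Sigma$ meets $\Pi$ in at most one half-line, so it spends time at most $2\delta$ in $B$. Lemma~\ref{lemma:sv} now gives $\int_Bu_0\,dp\le2A\delta^2/h$. Divide by $\pi\delta^2$.
\end{proof}

\subsection{Comparing means}
The balls $D(v,\delta)\subset\widehat S$, for $v\in\widehat\Sigma$, are standard and pairwise disjoint. Let $m_v$ be the mean of $u_0$ over the circle $\partial D(v,\delta)$, and put
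\[
\Omega:=\widehat S\setminus\bigcup_{v\in\widehat\Sigma}D(v,\delta),\qquad
G:=\Big(\int_\Omega|\nabla u_0|^2\,dp\Big)^{1/2}.
\]

\begin{lemma}\label{lemma:means}
For every $v\in\widehat\Sigma$, we have $|m_v-m_B|\le C\sqrt{\log(1/\delta)}\;G$.
\end{lemma}

\noindent\textbf{Remark:} This is where we use that $S$ is connected. If the constant may depend on $x$ and $U$, the lemma is just the Poincar\'e and trace inequalities on a large compact connected piece of $\Omega$. That version suffices for Theorem~\ref{theorem:mirrors} and for parts (1) and (2) of Theorem~\ref{theorem:illum}.

\begin{proof}
Let $N$ be the part of $\Omega$ which comes from $D(y,6\delta)$ and from its copy in the plane. It is connected, because the middle half of the slit remains in $\Omega$. After rescaling by $1/\delta$, it is a fixed bounded surface with smooth boundary. Let $m_y$ be the mean of $u_0$ over the circle of radius $4\delta$ about $y$ in $S\setminus U$. Dirichlet energy is scale invariant. So the Poincar\'e and trace inequalities on $N$ show that any two of
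\[
m_B,\quad m_{y_+},\quad m_{y_-},\quad m_y
\]
differ by at most $CG$.

It remains to compare the numbers $m_v$ for $v\in\Sigma\cup\{x,y\}$. Remove from $S$ the ball $D(y,4\delta)$ and the balls $D(v,\delta)$ for $v\in\Sigma\cup\{x\}$. What is left is a subset $S_0$ of $\Omega$. Extend $u_0$ from $S_0$ to a function $F$ on $S$ which is harmonic in each removed ball. The mean of $F$ over the removed ball with center $v$ is $m_v$.

Each removed ball is surrounded by an annulus in $S_0$ whose radii have ratio $3/2$, and these annuli are disjoint. On a cone of angle $\alpha$, the energy of $F$ in the ball is at most $\coth(2\pi\alpha^{-1}\log\frac32)$ times its energy in the annulus, as one checks on each angular Fourier mode. Hence $\|\nabla F\|_{L^2(S)}\le CG$.

We now use the two-dimensional Sobolev inequality in Trudinger's form~\cite{Trudinger}. On a smooth closed connected surface, every $F\in H^1$ satisfies
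\[
\|F-c_F\|_{L^q}\le C\sqrt q\,\|\nabla F\|_{L^2}\qquad(q\ge2)
\]
for some number $c_F$, with $C$ independent of $F$ and $q$. The same holds on $S$, which is bi-Lipschitz to a smooth surface. Each removed ball has area at least $\delta^2/C$, so H\"older's inequality gives
\[
|m_v-c_F|\le C\,\delta^{-2/q}\sqrt q\;G\qquad(v\in\Sigma\cup\{x,y\}).
\]
Taking $q=2+\log(1/\delta)$ finishes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lower}}
Fix $v\in\widehat\Sigma$, and let $m(r)$ be the mean of $u_0$ over $\partial D(v,r)$. Then $m(1/T)=1$ and $m(\delta)=m_v$. Also $\int_{1/T}^\delta dr/r=h$. Two applications of the Cauchy--Schwarz inequality give
\[
\int_{D(v,\delta)}|\nabla u_0|^2\,dp\ge\alpha_v\int_{1/T}^\delta m'(r)^2\,r\,dr\ge\frac{\alpha_v(1-m_v)^2}{h}\ge\frac{\alpha_v(1-2m_v)}h.
\]
By Lemmas~\ref{lemma:B} and~\ref{lemma:means}, $m_v\le A/h+KG$, where $K=C\sqrt{\log(1/\delta)}$. Sum over $v$ and add the energy on $\Omega$:
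\[
\int_{\widehat S}|\nabla u_0|^2\,dp\ge\frac Ah-\frac{2A^2}{h^2}-\frac{2AK}{h}\,G+G^2\ge\frac Ah-\frac{A^2(2+K^2)}{h^2}.
\]
Since $A\le C$ and $\delta\le1/2$, this is the required bound.\qed

\section{Billiards}\label{sec:billiards}

We finish by applying Theorem~\ref{theorem:main} to the doubles $S_P$ of \S\ref{subsec:double}.

\subsection{Segment mirrors}
We prove Theorem~\ref{theorem:mirrors}. Choose an open square $Q\supset\overline D$, and let $P$ be the intersection of $Q$ with the unbounded component of $\R^2\setminus\M$. This set is connected, since a path which leaves $D$ and returns can be rerouted along $\partial D$. So $P$ is a polygon containing $x$.

Choose a short segment $U\subset Q\setminus\overline D$, and lift $x$ and $U$ to one copy of $P$ in $S_P$. By (\ref{eq:main}), outside a set of directions of measure $O(1/\log L)$, the billiard trajectory from $x$ meets $U$ by time $L$. Such a trajectory has left $D$ by time $L$. Until it first leaves $D$, it coincides with the light ray in the plane. From that moment on the light ray is a half-line, because $D$ is convex and contains all the mirrors. Letting $L\to\infty$ shows that almost every ray escapes.\qed

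\subsection{Illumination}
We prove Theorem~\ref{theorem:illum}. Lift $x$ to $S_P$. Part (1) follows from Theorem~\ref{theorem:main} by folding.

\subsubsection{The dark set}
The lit set is open, because $\exp_x$ is a local isometry on the open set $O_x$. It is dense by part (1). Let $Z$ be the dark set, which is closed in $P$.

Suppose $Z$ has a connected subset $Z'$ with more than one point. Choose $z\in Z'$ and a closed round disc $\Delta\subset P\setminus\{x\}$, centered at $z$, which does not contain $Z'$. Let $K$ be the component of $z$ in the compact set $Z\cap\Delta$. Then $K$ is not a single point. Otherwise $z$ would have an open and closed neighborhood in $Z\cap\Delta$ missing $\partial\Delta$, and this would disconnect $Z'$.

If $K$ lies on a line, it contains a segment. By (\ref{eq:main}) some trajectory from $x$ meets that segment, which is impossible since $K$ is dark. So $K$ contains the vertices of a nondegenerate triangle. A dense trajectory passes through the interior of this triangle. Since $x\notin\Delta$, in doing so it traverses a full chord of $\Delta$. This chord separates two of the three vertices, so it meets the connected set $K$. This contradiction proves part (2).

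\subsubsection{The time needed}
Let $\epsilon$ be small. A ball of radius $\epsilon/2$ in $S_P$ has area at least a fixed multiple of $\epsilon^2$. It therefore contains a point $y$ whose distance from $\Sigma\cup\{x\}$ is at least a fixed multiple of $\epsilon$. So there is $c=c(P)>0$ such that, for all sufficiently small $\epsilon$, every ball of radius $\epsilon$ contains a segment $U$ as in Theorem~\ref{theorem:main}, with $\delta=c\epsilon$.

Let $C$ be the constant of that theorem for $S_P$, and take $L=\delta^{-C}$. The right side of (\ref{eq:main}) is then $1<2\pi$, so some ray from $x$ meets $U$ by time $L$. For $\epsilon\le c$ we have $L\le\epsilon^{-2C}$. Folding gives part (3), with $\kappa=2C$.\qed

\end{document}
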